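# Beyond the Burgess bound for twists of GL(2) L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a fixed cuspidal automorphic representation of $\mathrm{GL}(2)$ over a number field, and let $\chi$ be a Hecke character whose conductor has norm $q$. We prove that $L(1/2,\pi\otimes\chi)\ll q^{23/64+\varepsilon}$ for all cube-free conductors, in particular for prime conductors. We also prove a bound $q^{3/8-\delta}$, with an absolute $\delta>0$, for all conductors. This breaks the Burgess barrier $q^{3/8}$, which was reached over $\mathbb Q$ by Bykovskii in 1996 and over number fields by Yang in 2023.

## 1. Introduction

### 1.1 Previous results

Let $F$ be a number field with adele ring $\mathbb A$, and let $\pi$ be a fixed unitary cuspidal representation of $\mathrm{GL}_2(\mathbb A)$. Let $\chi$ be a unitary Hecke character with conductor $\mathfrak q$ of norm $q$ and with archimedean conductor $C_\infty(\chi)$. We seek bounds $L(1/2,\pi\otimes\chi)\ll q^{\vartheta+\varepsilon}$. Convexity gives $\vartheta=1/2$.

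Over $\mathbb Q$, the first subconvex bound is due to Duke, Friedlander and Iwaniec [DFI]. The *Burgess exponent* $\vartheta=3/8$ was obtained by Bykovskii [By] for holomorphic forms and by Blomer and Harcos [BH1] in general. Other methods arrive at the same exponent [FKM, AHLS]. Over number fields, after work including [Ve, BH2, Wu], Yang [Ya1] obtained $3/8$, also in the archimedean aspect. Burgess-type bounds remain the input in current work on uniform subconvexity [Ya2].

Smaller exponents are known in special situations:

- The Weyl exponent $1/3$ holds for self-dual twists by quadratic characters, by the cubic moment method of Conrey and Iwaniec [CI].
- There are improvements for high prime powers [BM, MS] and for suitably factorable moduli [LM].
- Petrow and Young [PY] proved the Weyl bound for Dirichlet $L$-functions, which is the Eisenstein analogue of the problem.

For general characters of prime conductor, no exponent below $3/8$ was known to our knowledge, even for $F=\mathbb Q$ and Ramanujan's cusp form of weight 12.

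### 1.2 The result

**Theorem.** *There is a constant $A=A(F)$ such that, for every $\pi$ and $\chi$ as above and every $\varepsilon>0$,*

$$L(1/2,\pi\otimes\chi)\ll_{F,\pi,\varepsilon}C_\infty(\chi)^A\,q^{3/8-\delta+\varepsilon},\qquad
\delta=\begin{cases}1/64&\text{if $\mathfrak q$ is cube-free},\\ 1/62208&\text{for arbitrary $\mathfrak q$.}\end{cases}$$

The level and central character of $\pi$ are arbitrary, and $\mathfrak q$ need not be prime to the level. In particular, for a holomorphic or Maass newform $f$ and a primitive Dirichlet character of cube-free modulus $q$,

$$L(1/2+it,f\otimes\chi)\ll_{f,\varepsilon}(1+|t|)^A q^{23/64+\varepsilon}.$$

We do not reach the Weyl exponent, which would be $\delta=1/24$. The dependence on $C_\infty(\chi)$ is only polynomial, and the second value of $\delta$ is not optimized.

### 1.3 The method

Suppose that $F=\mathbb Q$ and $q$ is prime. Bykovskii's second moment, with an amplifier of length $L$, gives roughly

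$$|L(1/2,\pi\otimes\chi)|^2\ll \frac qL+\frac{q^{1/2}}{L^3}|S|,\qquad S=\sum_{m,n\ll L^2}\alpha_m\beta_n\gamma_{m-n}K(n/m).$$

Here $K$ is a bounded hypergeometric sum modulo $q$, the sequences $\alpha,\beta$ are of divisor type, and $\gamma$ comes from the amplifier. Bounding $S$ trivially and taking $L=q^{1/4}$ gives the exponent $3/8$. To do better, one needs cancellation in a sum with three rough coefficients and variables of size about $q^{1/2}$.

We choose the amplifier to be a product, so that $m-n=hw$ with $h\ll q^{1/4}$ and the coefficient $\gamma$ factors accordingly. Along the progressions $m=x+iw$, $n=x+jw$, we have $h=i-j$ and

$$K(n/m)=K\Big(\frac{r+j}{r+i}\Big),\qquad r=x/w \bmod q.$$

Thus $S$ is controlled by the operator norms of a *one-parameter* family of small matrices $M(r)$, which do not involve $\alpha$ or $\beta$. We estimate $\sum_r\operatorname{tr}(M(r)M(r)^*)^3$ by complete sums in one variable. This permits $L=q^{9/32}$.

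The shift belongs to the tradition of Vinogradov, Burgess, Karatsuba and Friedlander–Iwaniec; see [FKMS] for its use with trace functions. Traces of matrix powers are used for bilinear forms with Kloosterman sums by Pascadi and by Blomer and Pascadi [BP]. The automorphic framework in §§4–5 adapts [By, BH1, Ya1], in the language of periods of [Ve]. The new ingredients are Lemma 2, Proposition 3, and their combination with a factorable amplifier.

### 1.4 Notation

We may assume that $q$ is large. Write $X\lesssim X'$ if $X\ll_{F,\pi,\varepsilon}q^\varepsilon X'$ for all $\varepsilon>0$. We prove both cases together, with the following parameters.

| | $\sigma$ | $\tau$ | $\eta$ |
|---|---|---|---|
| $\mathfrak q$ cube-free | $1/2$ | $2$ | $1/16$ |
| $\mathfrak q$ arbitrary | $1/432$ | $11/2$ | $1/15552$ |

Put

$$Y=q^{\sigma/2},\qquad N=q^{1/2+\eta},\qquad L=N^{1/2}.$$

In both cases $\delta=\eta/4$, and

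$$Y\le q^{1/4},\qquad L/Y\le q^{1/4},\qquad N^2/Y\le q.\tag{1.1}$$

Let $D=[F:\mathbb Q]$, let $\mathcal O$ be the ring of integers, and let $\mathrm N$ be the absolute norm. For an idele $z$ and $X\ge1$, let $B(X;z)$ be the set of $x\in F$ such that $x/z$ is integral at all finite places and has archimedean components of usual absolute value at most $X^{1/D}$. Put $B(X)=B(X;1)$, so that $\#B(X)\asymp X$. We use three standard facts.

**(C1)** The number of nonzero $x\in B(X;z)$ with $x/z$ divisible by an ideal $\mathfrak a$ is $O(X|z|/\mathrm N\mathfrak a)$. Summing over $\mathfrak a\mid\mathfrak q$ gives

$$\sum_{0\ne x\in B(X;z)}\mathrm N\gcd(x/z,\mathfrak q)\lesssim X|z|.$$

**(C2)** If $X\le q^{O(1)}$, a nonzero $n$ has $\lesssim1$ factorizations $n=bc$ with $b\in B(X;z)$ and $c\in B(X;z^{-1})$. Indeed, the ideal of $b/z$ divides $(n)$. The archimedean components of $b/z$ lie between $q^{-O(1)}$ and $q^{O(1)}$, which leaves $(\log q)^{O(1)}$ choices of unit.

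**(C3)** There are $\lesssim1$ ideals of norm at most $q^{O(1)}$ composed of primes dividing $\mathfrak q$. Also $C^{\#\{v\mid\mathfrak q\}}\lesssim1$ for fixed $C$.

## 2. Local character sums

Fix a place $v\mid\mathfrak q$. Let $\mathfrak o,\mathfrak p,\varpi$ be its valuation ring, maximal ideal and a uniformizer. Put $p=\#(\mathfrak o/\mathfrak p)$, and normalize $|\varpi|=1/p$ and $\operatorname{vol}(\mathfrak o)=1$. Let $k=v(\mathfrak q)\geq 1$.

In this section $\chi$ denotes $\chi_v|_{\mathfrak o^\times}$, extended by zero to $\mathfrak o$. Implied constants depend only on $F$, so $p\ll1$ when $v\mid2$.

### 2.1 Pointwise bounds

For $a,b,c,d\in\mathfrak o$ with $ad-bc\in\mathfrak o^\times$, define

$$\Phi_v(a,b,c,d)=\sum_{u\bmod\mathfrak p^k}\chi(au+b)\,\overline\chi(cu+d)\,\overline\chi(u).$$

Put $\rho(u)=(au+b)/(u(cu+d))$. Then

$$\frac{\rho'(u)}{\rho(u)}=-\frac{Q(u)}{u(au+b)(cu+d)},\qquad Q(u)=acu^2+2bcu+bd,$$

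and $Q$ has discriminant $-4bc(ad-bc)$.

Suppose that $k\ge2$, and put $\kappa=\lfloor k/2\rfloor$. Then $\psi_\chi(z)=\chi(1+z)$ is an additive character of $\mathfrak p^{k-\kappa}/\mathfrak p^k$, nontrivial on $\mathfrak p^{k-1}$. Let $\Phi_v^w$ be the part of $\Phi_v$ with $u\equiv w\pmod{\mathfrak p^\kappa}$. Shifting $u$ by elements of $\mathfrak p^{k-\kappa}$ shows that $\Phi_v^w=0$ unless

$$w(aw+b)(cw+d)\in\mathfrak o^\times,\qquad Q(w)\equiv0\pmod{\mathfrak p^\kappa}.\tag{2.1}$$

Call such a class $w$ *stationary*. The next lemma is a variant of [BH1, Proposition 2].

**Lemma 1.**

1. *If $bc=0$, then $|\Phi_v|\le p^{\min(k,v(b),v(c))}$.*
2. *If $abcd\ne0$ and $e=v(abcd)$, then $\Phi_v\ll p^{k/2+3e/4}$. For $k\ge2$ the same bound holds for $\sum_w|\Phi_v^w|$.*
3. *If in addition $k\le2$, then $\Phi_v\ll p^{k/2+\lfloor e/2\rfloor/2}$.*

*Proof.* In (1), $|\Phi_v|=|\sum_{u\text{ unit}}\chi(1+xu)|$ with $x=b+c$. By primitivity, this sum equals $p^k\mathbf 1_{v(x)\ge k}-p^{k-1}\mathbf 1_{v(x)\ge k-1}$.

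For (2) and (3), first let $k=1$. If $e\ge2$, the trivial bound suffices. If $e\le1$, the matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ is neither diagonal nor antidiagonal modulo $\mathfrak p$. Hence $\rho$ has a simple zero or pole modulo $\mathfrak p$, and Weil's bound gives $\Phi_v\ll p^{1/2}$.

Now let $k\ge2$. If $u_1,u_2$ are the roots of $Q$ in an algebraic closure, the ultrametric inequality gives

$$|Q(u)|\ge|4bc|^{1/2}\min(|u-u_1|,|u-u_2|).$$

So there are $O(p^{v(bc)/2})$ stationary classes, each contributing at most $p^{k-\kappa}\le p^{(k+1)/2}$. This proves (2) when $k$ is even, when $v\mid2$, and when $v(bc)\ge2$. If exactly one of $b,c$ lies in $\mathfrak p$, then $Q$ takes unit values on units, and there is no stationary class.

It remains to prove (2) when $k=2\kappa+1$ and $2bc$ is a unit. For stationary $w$, the identity $Q'(w)^2=\operatorname{disc}Q+4acQ(w)$ shows that $(\rho'/\rho)'(w)$ is a unit. For $h,z\in\mathfrak p^\kappa$,

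$$\frac{\rho(w+z+h)}{\rho(w+z)}\equiv\frac{\rho(w+h)}{\rho(w)}\big(1+hz(\rho'/\rho)'(w)\big)\pmod{\mathfrak p^{3\kappa}},$$

and $3\kappa\ge k$. The sum of $\chi$ of the left side over $h,z\in\mathfrak p^\kappa/\mathfrak p^k$ is $|\Phi_v^w|^2$. The $z$-sum vanishes unless $h\in\mathfrak p^{\kappa+1}$. Thus $|\Phi_v^w|^2\le p^k$, proving (2).

For (3) with $k=2$, the above gives $\Phi_v\ll p$ unless $b,c\in\mathfrak p$. In that case $e\ge2$ and

$$\Phi_v=\chi(a/d)\sum_{u\in(\mathfrak o/\mathfrak p^2)^\times}\psi_\chi\Big(\frac b{au}-\frac{cu}d\Big).$$

By Weil's bound for Kloosterman sums this is $O(p^{3/2})$, unless $b,c\in\mathfrak p^2$. In the latter case $e\ge4$, and the trivial bound suffices. ∎

### 2.2 The kernel

A *type* is a quadruple $(a_0,b_0,c_0,d_0)$ of nonnegative powers of $\varpi$ such that at least one of $m_0=a_0d_0$ and $n_0=b_0c_0$ equals $1$. Fix a type and put $e=v(m_0n_0)$. For $m,n\in\mathfrak o$, define

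$$K_v(m,n)=p^{-k/2}\,\Phi_v(a_0,b_0,c_0t,d_0),\qquad t=\frac{n/n_0}{m/m_0},$$

if $m/m_0$, $n/n_0$ and $m-n$ are all units. Otherwise put $K_v(m,n)=0$.

The function $K_v$ depends only on $m,n$ modulo $\mathfrak p^{k+e}$, and

$$K_v(um,un)=K_v(m,n)\qquad(u\in\mathfrak o^\times).\tag{2.2}$$

Suppose that $a,b,c,d$ have the same valuations as $a_0,b_0,c_0,d_0$ and that $ad-bc$ is a unit. The substitution $u\mapsto u\,ba_0/(ab_0)$ gives

$$\Phi_v(a,b,c,d)=p^{k/2}\,\chi\Big(\frac{ad_0}{a_0d}\Big)K_v(ad,bc).\tag{2.3}$$

### 2.3 Sums around a hexagon

For $\mathbf i,\mathbf j\in\mathfrak o^3$, with indices taken modulo 3, put

$$\Sigma_v(\mathbf i,\mathbf j)=\sum_{r\bmod\mathfrak p^{k+e}}\ \prod_{s=1}^3K_v(r+i_s,r+j_s)\,\overline{K_v(r+i_{s+1},r+j_s)},$$

$$\Lambda=(i_1-i_2)(j_1-i_3)(j_1-j_2)(j_1-j_3),\qquad\lambda=\min(v(\Lambda),k).$$

We call the six pairs $(i_s,j_s)$ and $(i_{s+1},j_s)$ the *edges*.

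**Lemma 2.**

(a) *If $k\le2$, then $\Sigma_v\ll p^{2e}\min(p^k,p^{k/2+\lambda})$.*

(b) *For all $k$, we have $\Sigma_v\ll p^{11e/2}\min(p^k,p^{k-k/432+\lambda})$.*

*Proof.* We may assume that $i-j$ is a unit for every edge $(i,j)$, since otherwise $\Sigma_v=0$.

The summand vanishes unless $m_0\mid r+i_1$ and $n_0\mid r+j_1$, which leaves at most $p^k$ classes $r$. Hence

$$|\Sigma_v|\le p^k\sup|K_v|^6.$$

By Lemma 1, this proves (a) when $e\ge1$, because then $k+3\lfloor e/2\rfloor\le k/2+2e$. It also proves (a) when $e=0$ and $\lambda\ge1$, and it proves (b) when $\lambda=k$. The first bound in (b) follows in the same way. Since (a) implies (b) for $k=1$, two cases remain.

**Case 1: $k=1$ and $e=\lambda=0$.** For $t\in\mathbb F_p\setminus\{0,1\}$ we have

$$\Phi_v(1,1,t,1)=\sum_{xy=t}\chi(1-x)\overline\chi(1-y),$$

which is real. Evaluating two Gauss sums shows that, for a nontrivial additive character $\psi$,

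$$\chi(-1)\,p\,\Phi_v(1,1,t,1)=\sum_{x_1x_2=ty_1y_2\ne0}\psi(x_1+x_2-y_1-y_2)\,\overline\chi(y_1)\chi(y_2).$$

The right side is Katz's hypergeometric sum for the disjoint lists $(1,1)$ and $(\chi,\overline\chi)$. By [Ka, §8.2 and Theorem 8.4.2], $p^{-1/2}\Phi_v(1,1,t,1)$ is therefore the trace function of a lisse sheaf $\mathcal H$ on $\mathbb P^1\setminus\{0,1,\infty\}$ with the following properties:

- It has rank two, is pure of weight zero, and is tame and geometrically irreducible.
- Its local monodromy at $0$ is a nontrivial unipotent block.
- Its local monodromy at $\infty$ is the sum of the Kummer characters $\chi$ and $\overline\chi$ if $\chi^2\ne1$, and a single Jordan block if $\chi^2=1$.

In particular, the local monodromy is nonscalar at both $0$ and $\infty$. The geometric monodromy group is reductive and contains a nontrivial unipotent element, so it contains $\mathrm{SL}_2$.

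For an edge $(i,j)$, let $\mathcal H_{ij}$ be the pullback of $\mathcal H$ under the automorphism $r\mapsto(r+j)/(r+i)$ of $\mathbb P^1$. It is lisse outside $\{-j,-i,\infty\}$. Then $\Sigma_v$ is the sum of the trace function of $\mathcal G=\bigotimes_{\text{edges}}\mathcal H_{ij}$ over the curve $\mathcal U=\mathbb A^1\setminus\{-i_s,-j_s:1\le s\le3\}$.

In the geometric fundamental group of $\mathcal U$, let $\Gamma_1$ and $\Gamma_2$ be the closed normal subgroups generated by inertia at $-j_1$ and at $-i_1$. On $\mathcal H_{i_1j_1}$, the Zariski closure of the image of each is nonscalar and normalized by $\mathrm{SL}_2$, so it contains $\mathrm{SL}_2$. The same then holds for the commutator subgroup $[\Gamma_1,\Gamma_2]$.

Since $\lambda=0$, the residue of $j_1$ differs from those of the other five variables. Thus $\Gamma_1$ acts trivially on the four sheaves involving $j_2$ or $j_3$. Since $i_1\not\equiv i_2,j_1$, the group $\Gamma_2$ acts trivially on $\mathcal H_{i_2j_1}$.

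So $[\Gamma_1,\Gamma_2]\subset\Gamma_1\cap\Gamma_2$ acts trivially on five factors of $\mathcal G$ and irreducibly on the sixth. Hence $\mathcal G$ has no geometric coinvariants, and $H^2_c(\mathcal U_{\overline{\mathbb F}_p},\mathcal G)=0$. The sheaf $\mathcal G$ is tame of rank 64 and $\mathcal U$ has at most seven punctures, so $\dim H_c^1\le320$. Deligne's theorem [De] gives $|\Sigma_v|\le320\,p^{1/2}$.

**Case 2: $k\ge2$ and $\lambda=v(\Lambda)<k$.** Decompose $K_v=\sum_wK_v^w$ according to $\Phi_v=\sum_w\Phi_v^w$. Suppose that $K_v^w(m,n)\ne0$. Write $(a,b,c,d)=(a_0,b_0,c_0t,d_0)$ and $\theta=cw/(cw+d)\in\mathfrak o$. The identity

$$(bc-ad)\theta^2-bc=-\frac{cd\,Q(w)}{(cw+d)^2},$$

together with (2.1) and $bc/(ad)=n/m$, gives

$$\theta^2\equiv\frac n{n-m}\pmod{\mathfrak p^\kappa}.\tag{2.4}$$

Adding $z\in\mathfrak p^{k-\kappa+e}$ to both $m$ and $n$ preserves the three unit conditions. It multiplies $t$ by $1+z(m-n)/(mn)$ modulo $\mathfrak p^k$. Therefore

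$$K_v^w(m+z,n+z)=K_v^w(m,n)\,\overline{\psi_\chi}\Big(z\theta\,\frac{m-n}{mn}\Big).$$

Now fix a class $w$ for each edge, and sum over $r$ in a coset of $\mathfrak p^{k-\kappa+e}$. The result is zero unless, throughout that coset,

$$\sum_{\text{edges }(i,j)}\pm\,\theta_{ij}\frac{i-j}{(r+i)(r+j)}\in\mathfrak p^{\kappa-e}.\tag{2.5}$$

Put $G(r)=\prod_s(r+i_s)$ and $H(r)=\prod_s(r+j_s)$. On the support of the summand, $G(r)H(r)$ has valuation $3e$. Multiplying (2.5) by it gives $\sum\pm X_{ij}\equiv0\pmod{\mathfrak p^\kappa}$ with $X_{ij}\in\mathfrak o$. By (2.4),

$$X_{ij}^2\equiv H(r)A_{ij}(r)\pmod{\mathfrak p^\kappa},\qquad A_{ij}(r)=(j-i)\frac{G(r)^2H(r)}{(r+i)^2(r+j)}.$$

Each $A_{ij}$ is a polynomial of degree 6.

Let $\mathcal N$ be the integral homogeneous polynomial of degree 16 defined by

$$\mathcal N(X_1^2,\dots,X_6^2)=\prod_{\pm}(X_1\pm X_2\pm\dots\pm X_6).$$

Then (2.5) implies $P(r)\equiv0\pmod{\mathfrak p^\kappa}$, where $P=H^{16}\mathcal N((A_{ij}))$. This polynomial has degree at most 144 and does not depend on the classes $w$. By Lemma 1(2),

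$$\Sigma_v\ll p^{9e/2}\,p^{k+e}\operatorname{vol}\{r\in\mathfrak o:|P(r)|\le p^{-\kappa}\}.\tag{2.6}$$

At $r=-j_1$, the four polynomials $A_{ij}$ involving $j_2$ or $j_3$ vanish, and

$$A_{i_1j_1}(-j_1)-A_{i_2j_1}(-j_1)=(j_1-i_1)(j_1-i_2)(j_1-i_3)\Lambda.$$

This difference has valuation at most $2\lambda$. Since $\mathcal N(A,A',0,0,0,0)=(A-A')^{16}$ and $H$ is monic, the Gauss norm of $P$ satisfies $\|P\|\ge p^{-32\lambda}$.

For $r\in\mathfrak o$ we have $|P(r)|=\|P\|\prod|r-r_0|$, the product being over the integral roots $r_0$ of $P$. So if $\kappa>32\lambda$, each $r$ counted in (2.6) lies within $p^{-(\kappa-32\lambda)/144}$ of a root. The volume in (2.6) is therefore at most

$$144\,p^{-\lceil(\kappa-32\lambda)/144\rceil},$$

and this bound is trivial if $\kappa\le32\lambda$. Since $\kappa\ge k/3$, we obtain (b). For $k=2$ and $e=\lambda=0$, the volume is at most $144/p$, which completes (a). ∎

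## 3. The trilinear estimate

Fix a type at every $v\mid\mathfrak q$, and put $K=\prod_{v\mid\mathfrak q}K_v$. Let $\mathfrak m_0,\mathfrak n_0$ be the ideals, supported on primes dividing $\mathfrak q$, that are locally generated by $m_0,n_0$. Put $\Delta=\mathrm N(\mathfrak m_0\mathfrak n_0)$.

For $m,n\in\mathcal O$, we have $K(m,n)=0$ unless $m\in\mathfrak m_0$ and $n\in\mathfrak n_0$ are nonzero and $m-n$ is prime to $\mathfrak q$. By Lemma 1(2), (C1) and (C3),

$$\sum_{m,n\in B(X)}|K(m,n)|\lesssim X^2\Delta^{-1/4}.\tag{3.1}$$

**Proposition 3.** *Fix $C\ge1$. Let $\alpha,\beta,\mu,\mu'$ be sequences bounded by 1 and supported on $B(CN)$, $B(CN)$, $B(CY)$, $B(CN/Y)$ respectively. Then, uniformly in the types,*

$$S:=\sum_{h,w}\mu_h\mu'_w\sum_{m-n=hw}\alpha_m\beta_nK(m,n)\ \lesssim\ N^2q^{-\eta}=q^{1/2}N.$$

*Proof.* By the support of $K$ and (C1), we may assume that $\|\alpha\|_2\|\beta\|_2\ll N\Delta^{-1/2}$. We may also restrict throughout to $w\in B(CN/Y)$ prime to $\mathfrak q$. Put $R=N^2/Y$.

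**Step 1: reduction to small matrices.** Let $J=B(Y)$ and $I=B(2^DCY)$. For $r$ modulo $\mathfrak q\mathfrak m_0\mathfrak n_0$, define the $I\times J$ matrix

$$M_{ij}(r)=\mu_{i-j}K(r+i,r+j).$$

For each $j\in J$, substitute $n=x+jw$ and $m=x+iw$, where $i=j+h\in I$. Averaging over $j$ and using (2.2), we get the exact identity

$$S=\frac1{\#J}\sum_w\mu'_w\sum_{x\in B(2^DCN)}\ \sum_{i\in I,\,j\in J}\alpha_{x+iw}\,\beta_{x+jw}\,M_{ij}(x/w).$$

Put

$$\omega(x,w)=\frac1{\#I}\Big(\sum_{i\in I}|\alpha_{x+iw}|^2\Big)^{1/2}\Big(\sum_{j\in J}|\beta_{x+jw}|^2\Big)^{1/2}\le1,\qquad\nu(r)=\sum_{x/w\equiv r}\omega(x,w).$$

Writing $\|M\|$ for the operator norm, Hölder's inequality gives

$$S\ll\sum_r\nu(r)\|M(r)\|\le\Big(\sum_r\nu(r)\Big)^{2/3}\Big(\sum_r\nu(r)^2\Big)^{1/6}\Big(\sum_r\|M(r)\|^6\Big)^{1/6}.\tag{3.2}$$

**Step 2: the multiplicities.** By Cauchy–Schwarz, $\sum_x\omega(x,w)\le\|\alpha\|_2\|\beta\|_2$ for each $w$. Hence

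$$\sum_r\nu(r)\ll R\Delta^{-1/2}.\tag{3.3}$$

The sum $\sum_r\nu(r)^2$ is at most the number of solutions of $xw'\equiv x'w\pmod{\mathfrak q}$. The element $xw'-x'w$ lies in $\mathfrak q\cap B(O(R))$, so it takes $O(1)$ values by (1.1) and (C1). Given this value and the pair $(x,w')$, there are $\lesssim1$ pairs $(x',w)$ with $x'\ne0$, by (C2). If $x'=0$, then $x\in\mathfrak q$, and there are $O((N/Y)^2)=O(R)$ such solutions. Thus

$$\sum_r\nu(r)^2\lesssim R.\tag{3.4}$$

**Step 3: the sixth moment.** We use $\|M\|^6\le\operatorname{tr}(MM^*)^3$ and expand the trace. Since the factors $\mu_{i-j}$ do not depend on $r$, the Chinese remainder theorem gives

$$\sum_r\|M(r)\|^6\le\sum_{\mathbf i\in I^3,\,\mathbf j\in J^3}|\Sigma(\mathbf i,\mathbf j)|,\qquad\Sigma=\prod_{v\mid\mathfrak q}\Sigma_v.$$

By Lemma 2 and (C3),

$$\Sigma(\mathbf i,\mathbf j)\lesssim\Delta^\tau\min\big(q,\ q^{1-\sigma}\,\mathrm N\gcd(\Lambda,\mathfrak q)\big).$$

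There are $O(Y^4)$ tuples whose six entries take at most four distinct values. They contribute $\lesssim\Delta^\tau qY^4$.

In any other tuple, at most one pair of entries coincides. The sum $\Sigma$ is invariant under a simultaneous cyclic shift of $\mathbf i$ and $\mathbf j$. The difference of a given pair of entries occurs in at most two of the three shifts of $\Lambda$. So, at the cost of a factor 3, we may assume that $\Lambda\ne0$.

Take $i_1$, $j_1$ and the four factors of $\Lambda$ as independent variables. By (C1), the sum of $\mathrm N\gcd(\Lambda,\mathfrak q)$ over these tuples is $\lesssim Y^6$. Since $Y^2=q^\sigma$, we obtain

$$\sum_r\|M(r)\|^6\lesssim\Delta^\tau(qY^4+q^{1-\sigma}Y^6)\ll\Delta^\tau qY^4.\tag{3.5}$$

**Step 4: conclusion.** Inserting (3.3)–(3.5) into (3.2) gives

$$S\lesssim N^2\Delta^{(\tau-2)/6}\Big(\frac q{YN^2}\Big)^{1/6}=N^2\Delta^{(\tau-2)/6}q^{-(\sigma/2+2\eta)/6}.$$

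In the cube-free case this is $N^2q^{-1/16}$, as required.

In the general case $\sigma/2=18\eta$, so the bound reads $S\lesssim N^2\Delta^{7/12}q^{-10\eta/3}$. By (3.1) and (C2) we also have $S\lesssim N^2\Delta^{-1/4}$. The geometric mean of these two bounds, with weights $3/10$ and $7/10$, is $N^2q^{-\eta}$. ∎

## 4. Amplification

After moving a fixed power $|\cdot|^{it}$ from $\pi$ to $\chi$, we may assume that $\pi$ lies in $L^2(\mathrm{GL}_2(F)\mathbb R_{>0}\backslash\mathrm{GL}_2(\mathbb A))$. Here $\mathbb R_{>0}$ is embedded diagonally in the archimedean centre. Let $\mathfrak f$ be the conductor of $\pi$, and write

$$\mathsf a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad\mathsf n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$

Let $\mathbf q$ be the idele with components $\varpi_v^{v(\mathfrak q)}$ at $v\mid\mathfrak q$ and $1$ elsewhere. Let $\xi$ be the adele with components $\mathbf q_v^{-1}$ at $v\mid\mathfrak q$ and $0$ elsewhere. With $du$ the Haar probability measure, define

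$$P_\varphi(y)=\int_{\widehat{\mathcal O}^\times}\varphi(g_u)\chi(u)\,du,\qquad g_u=\mathsf a(yu)\mathsf n(\xi).$$

**Proposition 4.** *There is an archimedean differential operator $\mathcal D$, depending only on $F$, with the following property. If $\varphi\in\pi$ is smooth and is a newvector at every finite place, and if $q^{-3/2}\le|y|\le q^{-1/2}$, then*

$$P_\varphi(y)\lesssim L^{-1/2}\big(\|\varphi\|+\|\mathcal D\varphi\|\big).$$

*Proof.* **Step 1: the archimedean test function.** We use the standard parametrix lemma of Duflo and Labesse (see [Ar, §4]). It gives an element $\mathcal D$ of the enveloping algebra and functions $f_1,f_2$ of class $C^{5D+1}$ on $\mathrm{GL}_2(F_\infty)/\mathbb R_{>0}$, supported in any prescribed neighbourhood of the identity, such that

$$\varphi=\pi(f_1)\mathcal D\varphi+\pi(f_2)\varphi$$

for all smooth $\varphi$. It therefore suffices to prove, for $f_\infty\in\{f_1,f_2\}$, that

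$$|P_{\pi(f_\infty)\varphi}(y)|^2\lesssim L^{-1}\|\varphi\|^2.\tag{4.1}$$

Write $f^*(g)=\overline{f(g^{-1})}$ and $k_\infty=f_\infty*f_\infty^*$. We choose the neighbourhood compact, and so small that the diagonal entries are invertible on the support of $k_\infty$.

**Step 2: the amplifier.** Consider the prime ideals not dividing $\mathfrak f\mathfrak q$, of norm in $(X,2X]$, that have a generator $\equiv1\pmod{\mathfrak f}$. For each, choose one such generator with all conjugates of size $\asymp X^{1/D}$. Let $\mathcal P(X)$ be the set of these generators. If $X$ is a fixed positive power of $q$, the normalized Hecke eigenvalues satisfy

$$\sum_{\ell\in\mathcal P(X)}|\lambda_\pi(\ell)|\gtrsim X.\tag{4.2}$$

To see this, sum $-\frac{L'}{L}(s,\pi\times(\widetilde\pi\otimes\varsigma))$ over the ray class characters $\varsigma$ modulo $\mathfrak f$, omitting the Euler factors at $\mathfrak f$. The resulting series has nonnegative coefficients. By [JS, Sh] it is holomorphic on $\operatorname{Re}s\ge1$, apart from a simple pole at $s=1$. The Wiener–Ikehara theorem gives

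$$\sum_{\ell\in\mathcal P(X)}|\lambda_\pi(\ell)|^2\gg X/\log X.$$

Here higher prime powers and primes dividing $\mathfrak q$ are negligible, by the exponent $7/64$ towards Ramanujan [BB]. The adjoint lift [GJ] and Rankin–Selberg theory give $\sum_{\ell\in\mathcal P(X)}|\lambda_\pi(\ell)|^4\lesssim X$. Now (4.2) follows from Hölder's inequality.

Let

$$\mathcal M=\Big\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in M_2(\widehat{\mathcal O}):c\equiv0\ (\mathfrak f\mathfrak q),\ d\equiv1\ (\mathfrak f)\Big\},\qquad U=\mathcal M\cap\mathrm{GL}_2(\widehat{\mathcal O}).$$

The group $U$ fixes $\varphi$. With $\mathrm{GL}_2(\widehat{\mathcal O})$ of volume 1, we have $\operatorname{vol}(U)^{-1}\lesssim q$. For $\ell,\ell'\equiv1\pmod{\mathfrak f}$ prime to $\mathfrak q$, define a function on the finite adelic points of $\mathrm{GL}_2$ by

$$T_{\ell,\ell'}(g)=\frac{\mathbf 1\big[\ell'g\in\mathcal M,\ \det(\ell'g)\in\ell\ell'\widehat{\mathcal O}^\times\big]}{\operatorname{vol}(U)\,\mathrm N(\ell\ell')^{1/2}}.$$

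For $\ell,\ell'\in\mathcal P(X)$, the function $T_{\ell,1}$ acts on $\varphi$ by $\lambda_\pi(\ell)$, and the Hecke relations read

$$T_{\ell,1}*T_{\ell',1}^*=T_{\ell,\ell'}+\mathbf 1_{\ell=\ell'}T_{1,1}.$$

These functions commute, and they are multiplicative in pairs of indices with coprime products.

Put $\mathcal P_1=\mathcal P(Y)$ and $\mathcal P_2=\mathcal P(L/Y)$. For large $q$ these involve disjoint sets of primes. Choose $\epsilon_\ell$ of modulus 1 with $\epsilon_\ell\lambda_\pi(\ell)=|\lambda_\pi(\ell)|$, and extend it multiplicatively. Set

$$f=f_\infty\otimes\Big(\sum_{\ell\in\mathcal P_1}\epsilon_\ell T_{\ell,1}\ *\sum_{\ell\in\mathcal P_2}\epsilon_\ell T_{\ell,1}\Big).$$

By (4.2), $\pi(f)\varphi$ is $\pi(f_\infty)\varphi$ times a scalar that is $\gtrsim L$. Moreover

$$f*f^*=\sum_{\mathcal L}c_{\mathcal L}\sum_{\ell,\ell'\in\mathcal L}\epsilon_\ell\overline{\epsilon_{\ell'}}\;k_\infty\otimes T_{\ell,\ell'}.\tag{4.3}$$

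Here $\mathcal L$ runs over the four sets $\{1\}$, $\mathcal P_1$, $\mathcal P_2$, $\mathcal P_1\mathcal P_2$. Their elements have norm $\asymp L'$, where $L'=1,\ Y,\ L/Y,\ L$ respectively, and $c_{\mathcal L}\ll L/L'$.

**Step 3: the geometric expansion.** The operator $\pi(f)$ is given by the kernel $\sum_{\gamma\in\mathrm{GL}_2(F)}f(g^{-1}\gamma g')$. Applying Cauchy–Schwarz in $g'$ and unfolding gives

$$|P_{\pi(f)\varphi}(y)|^2\le\|\varphi\|^2\iint\chi(u)\overline\chi(u')\sum_{\gamma\in\mathrm{GL}_2(F)}(f*f^*)(g_u^{-1}\gamma g_{u'})\,du\,du'.\tag{4.4}$$

Consider the contribution of $k_\infty\otimes T_{\ell,\ell'}$. Put $z=y/\mathbf q$, so that $q^{-1/2}\le|z|\le q^{1/2}$. Write

$$\ell'\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad b'=b/z,\qquad c'=cz,\qquad\gamma'=\begin{pmatrix}a&b'\\c'&d\end{pmatrix}.$$

Up to the outer factors $\mathsf a(u)^{-1}$ and $\mathsf a(u')$, which lie in $U$, the component of $\ell'g_u^{-1}\gamma g_{u'}$ at a place $v\nmid\mathfrak q$ is $\gamma'_v$. At $v\mid\mathfrak q$ it is

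$$\begin{pmatrix}a-uc'&\mathbf q_v^{-1}\big(au'+b'-u(c'u'+d)\big)\\ \mathbf q_vc'&d+c'u'\end{pmatrix}.$$

This matrix lies in $\mathcal M_v$ exactly when $\gamma'_v$ is integral, $c'\equiv0$ and $d\equiv1$ modulo $\mathfrak f$, and

$$au'+b'\equiv u(c'u'+d)\pmod{\mathbf q_v}.$$

Since $\det\gamma'$ is a unit at $v$, the two sides cannot both be nonunits. So both are units, and $u'$ determines $u$ modulo $\mathbf q_v$. The integral over $u,u'$ therefore equals

$$\frac{\Phi(\gamma')}{\big(\#(\mathcal O/\mathfrak q)^\times\big)^2},\qquad\Phi(\gamma')=\prod_{v\mid\mathfrak q}\Phi_v(a,b',c',d).$$

Combining this with (4.3) and (4.4), we obtain

$$L^2\,|P_{\pi(f_\infty)\varphi}(y)|^2\lesssim\|\varphi\|^2\sum_{\mathcal L}\frac L{qL'^2}\,|\mathcal S_{\mathcal L}|,\tag{4.5}$$

where, with $x_\ell=\epsilon_\ell(L'/\mathrm N\ell)^{1/2}$,

$$\mathcal S_{\mathcal L}=\sum_{\ell,\ell'\in\mathcal L}x_\ell\overline{x_{\ell'}}\sum_{\upsilon\in\mathcal O^\times}\ \sum_{ad-bc=\upsilon\ell\ell'}k_\infty(\gamma'_\infty/\ell')\,\Phi(\gamma').$$

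The inner sum is over $a,b,c,d\in F$ such that $\gamma'$ is integral at the finite places, with $c'\equiv0$ and $d\equiv1$ modulo $\mathfrak f$. By (4.5), the bound (4.1) follows once we show that

$$\mathcal S_{\mathcal L}\lesssim qL'^2.\tag{4.6}$$

The determinant $\upsilon\ell/\ell'$ of $\gamma'_\infty/\ell'$ has norm $\asymp1$. In a nonzero term, this matrix therefore lies in a fixed compact subset of $\mathrm{GL}_2(F_\infty)$. Hence $\upsilon$ lies in a fixed finite set, and for a fixed $C$,

$$a,d\in B(CL')\setminus\{0\},\qquad b\in B(CL';z),\qquad c\in B(CL';z^{-1}).\tag{4.7}$$

**Step 4: the terms with $bc=0$.** Given $\ell,\ell',\upsilon$, there are $\lesssim1$ pairs $(a,d)$, by (C2). By Lemma 1(1) and (C1), the sum of $|\Phi(\gamma')|$ over $b,c$ is

$$\lesssim q+L'|z|+L'|z|^{-1}\ll q.$$

So these terms satisfy (4.6).

**Step 5: the terms with $bc\ne0$.** Put $m=ad$ and $n=bc=b'c'$. These lie in $B(C^2L'^2)$. Sort the terms by the valuations of $a,b',c',d$ at the places dividing $\mathfrak q$. By (C3) there are $\lesssim1$ classes, and each specifies a type at every $v\mid\mathfrak q$. Within one class, (2.3) gives

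$$\Phi(\gamma')=q^{1/2}\,\zeta(a,d)\,K(m,n),\qquad|\zeta(a,d)|=1.$$

By (C2), each pair $(m,n)$ arises $\lesssim1$ times. So (3.1) bounds the contribution of the class by $\lesssim q^{1/2}L'^4$. For the first three sets $\mathcal L$ we have $L'\le q^{1/4}$ by (1.1), and (4.6) follows.

Finally let $\mathcal L=\mathcal P_1\mathcal P_2$, so that $L'=L$. We first separate variables. Choose fixed functions $V_1\in C_c^\infty(F_\infty^\times)$ and $V_2\in C_c^\infty(\mathbb R_{>0})$ that equal 1 at all the points $\ell'/L^{1/D}$ and $\mathrm N(\ell\ell')/L^2$, respectively. Put

$$\Psi(g,x)=k_\infty(g/x)\,V_1(x)\,V_2(|\det g|_\infty).$$

This is a fixed, compactly supported function of class $C^{5D+1}$ on $M_2(F_\infty)\times F_\infty\cong\mathbb R^{5D}$. Its Fourier transform is therefore integrable. Whenever $ad-bc=\upsilon\ell\ell'$, we have

$$k_\infty(\gamma'_\infty/\ell')=\Psi(\gamma'_\infty/L^{1/D},\ \ell'/L^{1/D}).$$

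Keep the restrictions (4.7) and the finite set of units $\upsilon$, and apply Fourier inversion to $\Psi$. At bounded cost, this replaces the weight by a product of five unimodular functions, of $a$, $b$, $c$, $d$ and $\ell'$ separately.

Write $\ell=\ell_1\ell_2$ with $\ell_i\in\mathcal P_i$, and put

$$h=\ell_1\in B(O(Y)),\qquad w=\upsilon\ell_2\ell'\in B(O(N/Y)).$$

The determinant equation becomes $m-n=hw$. The coefficient $x_\ell$ is a function of $\ell_1$ times a function of $\ell_2$.

Collect the factors and conditions involving $(a,d)$ into $\alpha_m$, those involving $(b,c)$ into $\beta_n$, those involving $\ell_1$ into $\mu_h$, and those involving $(\upsilon,\ell_2,\ell')$ into $\mu'_w$. All four sequences are $\lesssim1$, by (C2). Proposition 3 bounds the contribution of the class by

$$\lesssim q^{1/2}\cdot q^{1/2}N=qL^2.$$

This proves (4.6), and hence the proposition. ∎

## 5. Proof of the Theorem

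In this section implied constants may also contain a fixed power of $C_\infty(\chi)$.

Fix $V\in C_c^\infty(F_\infty^\times)$ such that $\widetilde V(s)=\int V(y)|y|^sd^\times y$ satisfies $\widetilde V(0)=1$. Let $\psi$ be the standard additive character of $F\backslash\mathbb A$, and let $\mathfrak d$ be the different. Choose $\varphi\in\pi$ with Whittaker function $W=W_\infty\prod_{v<\infty}W_v$ as follows.

- For finite $v$, $W_v$ is the newvector, normalized so that $W_v(\mathsf a(y))=1$ when $y$ generates $\mathfrak d_v^{-1}$.
- At infinity, $W_\infty(\mathsf a(y))=\overline{\chi_\infty}(y)V(y)$. This is possible because the Kirillov model contains $C_c^\infty(F_\infty^\times)$.

The Lie algebra acts on the Kirillov model by differential operators. Hence $\|\varphi\|+\|\mathcal D\varphi\|$ is bounded by a fixed power of $C_\infty(\chi)$.

Since $\varphi$ is cuspidal, the integral

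$$Z(s)=\int_{F^\times\backslash\mathbb A^\times}P_\varphi(y)\chi(y)|y|^s\,d^\times y$$

is entire. For large $\operatorname{Re}s$ it unfolds to $\int_{\mathbb A^\times}W(\mathsf a(y))\psi(y\xi)\chi(y)|y|^sd^\times y$.

At a finite place $v\nmid\mathfrak q$, the local integral is the local $L$-factor times an elementary factor from the different. At $v\mid\mathfrak q$, the function $W_v(\mathsf a(y))$ is invariant under units, so the integral over units is a Gauss sum. It vanishes unless $y$ generates $\mathfrak d_v^{-1}$, and then it has modulus $p^{-k/2}(1-1/p)^{-1}$ in the notation of §2. Consequently

$$Z(s)=g_\chi\,(\mathrm N\mathfrak d)^s\,\widetilde V(s)\,L^{(\mathfrak q)}(1/2+s,\pi\otimes\chi),\qquad q^{-1/2}\ll|g_\chi|\lesssim q^{-1/2},\tag{5.1}$$

where $L^{(\mathfrak q)}$ omits the Euler factors at $v\mid\mathfrak q$.

The omitted factors equal 1 unless $v\mid\mathfrak f$. At those finitely many places they are bounded at $1/2$, and their reciprocals are bounded in the critical strip. In particular,

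$$L(1/2,\pi\otimes\chi)\ll q^{1/2}|Z(0)|.\tag{5.2}$$

Let $E(t)$ be the integral of $P_\varphi(y)\chi(y)$ over the compact set of idele classes of norm $t$, so that $Z(s)=\int_0^\infty E(t)t^s\,dt/t$. Apply Mellin inversion on the lines $\operatorname{Re}s=\pm1/2$. By (5.1), the rapid decay of $\widetilde V$ and the convexity bound,

$$E(t)\lesssim\min\big((qt)^{-1/2},(qt)^{1/2}\big).$$

So the ranges $t>q^{-1/2}$ and $t<q^{-3/2}$ contribute $\lesssim q^{-1/4}$ to $Z(0)$. By Proposition 4, the remaining range contributes $\lesssim L^{-1/2}$. Since $L=q^{1/4+\eta/2}$, the bound (5.2) gives

$$L(1/2,\pi\otimes\chi)\lesssim q^{1/2}L^{-1/2}+q^{1/4}\ll q^{3/8-\eta/4}.$$

Finally, $\eta/4=1/64$ for cube-free $\mathfrak q$, and $\eta/4=1/62208$ in general. ∎
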